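\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Typical Complexity and Pure States\\ of the Random Orthogonal Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the mean-field ({\sc tap}) equations of the Ising model with a random
symmetric orthogonal interaction matrix. From a heuristic computation of the
average number of solutions, Parisi and Potters predicted an extensive
configurational entropy $\Sigma$ between the static transition and a higher
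temperature $T_{\rm M}$. We prove their formula for a typical sample, in this
whole range of temperatures. We also show that the solutions are the states of
the system. Up to an exponentially small weight, the Gibbs measure splits into
$e^{N\Sigma+o(N)}$ well separated pure states, each of weight
$e^{-N\Sigma+o(N)}$ and each centered at an exact and stable {\sc tap}
solution. Above $T_{\rm M}$ the non-trivial solutions with the equilibrium
energy have exponentially small total weight.
\end{abstract}

\newpage
How many states contribute to the partition function of one sample of the
random orthogonal model ({\sc rom}) of Ref.\ \cite{MPR}? Parisi and Potters
\cite{PP} derived the {\sc tap} equations of this model and counted their
solutions by the method of Bray and Moore \cite{BM}. They found the two
temperatures of the usual glass scenario \cite{KT,MON}:
\begin{itemize}
\item $T_{\rm M}\approx0.134$, below which exponentially many solutions
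contribute to the partition function;
\item $T_{\rm RSB}\approx0.065$, the static transition, below which the
paramagnetic free energy is no longer correct.
\end{itemize}
Their argument has four uncontrolled steps. It averages the number of solutions
instead of its logarithm. It drops the absolute value of a determinant. It
selects one saddle point among several. Finally, it assumes that the solutions
describe the Gibbs measure. We remove all four for the solutions that matter at
equilibrium.

Rigorous work on orthogonally invariant couplings has mostly concerned high
temperature. There the free energy \cite{BS,FW} and the {\sc tap} equations for
the global magnetization \cite{FLS} are known; the explicit condition of Ref.\
\cite{FMWW} reads $T>2$ in our units. A recent preprint \cite{OAI} gives a
variational formula for the free energy at every temperature, which we do not
use. We know of no rigorous count of {\sc tap} solutions for these couplings.

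More is known for Gaussian couplings. Annealed {\sc tap} complexities are
studied in Refs.\ \cite{FMM,BOU}. For the spherical $p$-spin model, Ben Arous
and Jagannath \cite{BAJ} construct exponentially many {\sc tap} states near the
static transition, which carry at least a fraction $e^{-o(N)}$ of the Gibbs
measure. A splitting of almost all of the measure (``shattering'') is proved for
large $p$ in Refs.\ \cite{AMS,GJK,EA}. For {\sc rom} we obtain this splitting
all the way to the predicted threshold, together with the exact exponential
number and weight of the states.

Several of our tools are borrowed. We use planting as in Refs.\ \cite{ACO,AMS},
and Bolthausen's conditioning method \cite{BOL} for the divergence-free
iterations of Refs.\ \cite{MP,RSF,TAK}. We bound an entropy by integrating the
error of such an iteration, as in Ref.\ \cite{DAM}. Local concavity near a late
iterate was studied by Celentano \cite{CEL}, and the idea of deducing it from a
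first moment over approximate solutions is due to Huang \cite{HUA}.

Section~\ref{S_MODEL} defines the model and states the results.

Section~\ref{S_NUMB} bounds the number of solutions from above and shows that
the unstable ones are exponentially rarer.

Section~\ref{S_ITER} attaches an approximate solution to a typical
configuration, and bounds the number of configurations attached to the same
one.

Section~\ref{S_DEC} combines the two bounds. The elementary estimates that
locate the transitions are in the appendix.

\section{The Model}\label{S_MODEL}

\subsection{Random Orthogonal Model}
Let $N$ be even and $J=ODO^T$, where $O$ is Haar distributed on $SO(N)$ and $D$
is diagonal with $N/2$ entries $+1$ and $N/2$ entries $-1$. The Hamiltonian is
\[
H(\sigma)=-\tfrac12\,\sigma\cdot J\sigma,\qquad\sigma\in\{\pm1\}^N .
\]
The diagonal of $J$ does not contribute to $H$, since $\tr J=0$. We write $Z$
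for the partition function at inverse temperature $\beta$, and $\mu$ for the
Gibbs measure.

For vectors we put $\la x,y\ra=x\cdot y/N$ and $\|x\|^2=\la x,x\ra$, and all
distances refer to this norm. Functions act entry by entry, and a bar denotes
the average of the entries. ``With high probability'' (w.h.p.) means with
probability tending to one as $N\to\infty$.

We shall use three standard facts \cite{MEC,MUI}.
\begin{itemize}
\item[(F1)] For a fixed vector $v$, the ratio $x=\la v,Jv\ra/\|v\|^2$ has
density proportional to $(1-x^2)^{N/4-1}$. Given $x$, the vector $Jv-xv$ is
uniform on the sphere of radius $\|v\|\sqrt{1-x^2}$ in $v^\perp$.
\item[(F2)] Given $Jv$, the restriction of $J$ to the orthogonal complement of
$v$ and $Jv$ is a {\sc rom} matrix of size $N-2$.
\item[(F3)] A function of $O$ that is $\ell$-Lipschitz for the Hilbert--Schmidt
norm deviates from its mean by $t$ with probability at most
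$2e^{-cNt^2/\ell^2}$.
\end{itemize}
By (F1), $N^{-1}\log\E Z\to\log2+G(\beta)$, where
\[
G(y)=\max_{|x|<1}\left[\tfrac12xy+\tfrac14\log(1-x^2)\right]
\]
is the function of Refs.\ \cite{MPR,PP}. The static transition is
\[
\beta_c=\sup\{\beta:\ N^{-1}\log Z\to\log2+G(\beta')
\text{ in probability at every }\beta'\le\beta\}.
\]

\subsection{Mean-Field Free Energy}
For $0\le\chi\le1$ define
\[
\rho=2G'(\beta\chi),\qquad R=\beta\rho,\qquad
\kappa=\beta(1-\rho^2),\qquad k=\beta\kappa .
\]
Explicitly $R=\sqrt{\beta^2+1/4\chi^2}-1/2\chi$. A prime on $R$ is a derivative
in $\chi$. From $\beta\chi=\rho/(1-\rho^2)$ one gets
\begin{equation}\label{E_ID1}
\begin{gathered}
\kappa\chi=\rho,\qquad k\chi=R,\qquad k=\beta^2-R^2,\\
\frac1{R'}=\frac1k+2\chi^2=\frac1{\kappa^2}+\chi^2,\qquad
\frac{d}{d\chi}\log(1-\rho^2)=-2\chi R' .
\end{gathered}
\end{equation}
The values at $\chi=1$ are written $\rho_1$ and $R_1$. They satisfy
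$R_1=\rho_1^2/(1-\rho_1^2)$ and $\beta^2=R_1(1+R_1)$. The paramagnetic energy is
$-\rho_1/2$, and the paramagnetic entropy is
\[
s_0=\log2+\tfrac14\log(1-\rho_1^2).
\]
If $\gamma=R_1-R(\chi)$, $q=1-\chi$ and $a=q-\gamma\chi$, then
$\gamma(1+\gamma+2R)=\beta^2-R^2-R=kq$, and it follows that
\begin{equation}\label{E_ID2}
\gamma(1+\gamma)=k(q-2\gamma\chi),\qquad \kappa a=\frac{\gamma}{\rho_1},\qquad
(1+\gamma)^2-\frac{\gamma^2}{\rho_1^2}=\frac{1-\rho^2}{1-\rho_1^2}.
\end{equation}

Let $h(m)$ be the entropy of a spin with mean $m$. The free energy of Ref.\
\cite{PP}, multiplied by $-\beta/N$, is
\[
\Phi(m)=\overline{h(m)}+\tfrac\beta2\la m,Jm\ra+G(\beta\chi),
\qquad\chi=1-\|m\|^2 .
\]
A {\sc tap} solution is a critical point of $\Phi$ in $(-1,1)^N$. With
$m=\tanh\theta$ the equation is $\theta=\beta Jm-R(\chi)m$. The energy and
entropy of a solution are
\[
e(m)=-\partial_\beta\Phi=-\frac{\la\theta,m\ra+R}{2\beta},\qquad
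s(m)=\Phi+\beta e=\overline{h(m)}+\tfrac14\log(1-\rho^2).
\]
For any fixed $\chi$ put $u(\theta)=\kappa(\tanh\theta-\chi\theta)$. Since
$J^2=1$ we have $(1+\rho J)(\beta J-R)=\kappa J$, and so
\begin{equation}\label{E_TAPU}
Ju(\theta)-\theta=(1+\rho J)(\beta Jm-Rm-\theta).
\end{equation}
Thus the {\sc tap} equation can be written $Ju(\theta)=\theta$.

\subsection{Results}
For a Gaussian variable $\theta$ with mean and variance both equal to $\gamma$,
put
\[
M(\gamma)=\E\sech^2\theta,\qquad h_\gamma=\E\,h(\tanh\theta).
\]
The following identities are classical \cite{GSV}: $M'=-\E\sech^4\theta$,
$h_\gamma=\frac12\int_\gamma^\infty M$, $M<1/(1+\gamma)$,
$\E\,\theta\tanh\theta=\gamma$, and
$\E\varphi(\theta)=\E\varphi(\theta)\tanh\theta$ for odd $\varphi$. Define
\[
\tau(\gamma)=\gamma-R_1+R(M(\gamma)),\qquad
\beta_{\rm M}=\inf\{\beta:\ \tau(\gamma)\le0\text{ for some }\gamma>0\}.
\]
For $\gamma>0$, $\tau(\gamma)$ is strictly decreasing in $\beta$. For
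$\beta>\beta_{\rm M}$ let $\gamma_*$ be the largest zero of $\tau$, and put
\begin{equation}\label{E_SIGMA}
\begin{gathered}
\chi_*=M(\gamma_*),\qquad q_*=1-\chi_*,\\
s_1=h_{\gamma_*}+\tfrac14\log(1-\rho(\chi_*)^2),\qquad\Sigma=s_0-s_1 .
\end{gathered}
\end{equation}
This $\Sigma$ is the complexity of the contributing solutions in Ref.\
\cite{PP}, where $\gamma$ appears as $2\beta\Delta$, and
$1/\beta_{\rm M}=T_{\rm M}$.

We count solutions at a small but macroscopic resolution $r$. Let
$\cN(\eps,r,s)$ be the largest size of a set of {\sc tap} solutions, at mutual
distances at least $r$, that satisfy
\[
\|m\|\ge r,\qquad|e(m)+\rho_1/2|\le\eps,\qquad|s(m)-s|\le\eps .
\]

\begin{theorem}\label{T_COUNT}
(a) Let $\beta>0$ and $0<r<1$. There is $c\ge0$, with $c>0$ if
$\beta<\beta_{\rm M}$, such that for every $\zeta>0$ and all small enough
$\eps$, w.h.p.
\[
\cN(\eps,r,s)\le e^{N(s_0-s-c+\zeta)}\quad\text{for all }s .
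\]
(b) Let $\beta_{\rm M}<\beta<\beta_c$ and let $r$ be small enough. For all
$\eps,\zeta>0$, w.h.p.
\[
\cN(\eps,r,s_1)\ge e^{N(\Sigma-\zeta)} .
\]
\end{theorem}

So $N^{-1}\log\cN(\eps,r,s_1)$ tends to $\Sigma$ in probability, as
$N\to\infty$ and then $\eps\to0$. A solution has weight
$e^{N\Phi}\approx e^{N(s+\beta\rho_1/2)}$. The total weight of the solutions
counted therefore equals $Z$ to exponential order for
$\beta_{\rm M}<\beta<\beta_c$, and is exponentially smaller for
$\beta<\beta_{\rm M}$.

\begin{theorem}\label{T_STATES}
Let $\beta_{\rm M}<\beta<\beta_c$. There is $r_0>0$ with the following property.
For every $\eps>0$ there is $c>0$ such that w.h.p.\ there exist sets of
configurations $\cC_1,\dots,\cC_n$ and {\sc tap} solutions $m^1,\dots,m^n$ for
which:
\begin{itemize}
\item[(i)] $\mu(\bigcup_\alpha\cC_\alpha)\ge1-e^{-cN}$, and different sets are
at distance at least $c$;
\item[(ii)] $N^{-1}\log n$ and every $-N^{-1}\log\mu(\cC_\alpha)$ are within
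$\eps$ of $\Sigma$;
\item[(iii)] the $m^\alpha$ are at mutual distances at least $r_0$, and
$\nabla^2(N\Phi)\preceq-r_0$ within distance $r_0$ of each; moreover
$\|m^\alpha\|^2$, $e(m^\alpha)$, $s(m^\alpha)$ are within $\eps$ of $q_*$,
$-\rho_1/2$, $s_1$;
\item[(iv)] the mean of $\mu(\cdot\,|\,\cC_\alpha)$ is within $\eps$ of
$m^\alpha$, and two independent samples from this measure satisfy
$\E|\la\sigma,\sigma'\ra-q_*|\le\eps$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T_WINDOW}
We have $\beta_{\rm M}<8.5$ and $15\le\beta_c<15.5$. On
$(\beta_{\rm M},\beta_c)$ the complexity $\Sigma$ is positive and strictly
decreasing.
\end{theorem}

We need one property of $\tau$, which is proved in the appendix.

\begin{lemma}\label{L_TAU}
If $\beta>\beta_{\rm M}$, then $\tau'>0$ on $[\gamma_*,\infty)$.
\end{lemma}

At $\gamma_*$ this says $R'(\chi_*)\,\E\sech^4\theta<1$, which is the analogue
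of Plefka's stability condition \cite{PLE}.

\section{Number of TAP Solutions}\label{S_NUMB}

We count solutions through the volume of the region where the equation holds
approximately. This needs a bound on a determinant, but not its sign.

\subsection{The Determinant}
Let $S$ be a diagonal matrix with entries in $[0,1]$ and mean $\chi$, and put
$T=\kappa J(S-\chi)$. For $S=\sech^2\theta$, the matrix $1-T$ is the Jacobian of
$\theta-Ju(\theta)$. The next lemma says, in a regularized form, that
$|\det(1-T)|\le e^{o(N)}$. It assumes no stability condition.

\begin{lemma}\label{L_DET}
For every $\zeta>0$ there is $C$ such that w.h.p.\ the following holds for all
$S$ at once. There is a matrix $B$ with
\[
\|B\|_{\rm op}\le C,\qquad|\det B|\ge e^{-\zeta N},\qquad
\|(1-T)B-1\|_{\rm HS}\le\zeta\sqrt N .
\]
\end{lemma}

\begin{proof}
For $0\le b\le\chi$ write $R_b,\rho_b,\kappa_b$ for the values at $b$, and put
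\[
V_b=1+(R-R_b)S,\qquad S_b=SV_b^{-1},\qquad\varphi(b)=\overline{S_b}-b .
\]
Then $\varphi(0)\ge0$, $\varphi(\chi)=0$ and
$\varphi'(b)=R'(b)\overline{S_b^2}-1$. Take $b=\chi$ if $\varphi'(\chi)\le0$.
Otherwise take the largest zero of $\varphi$ below $\chi$. In both cases
$\varphi(b)=0$, $\varphi'(b)\le0$ and $\varphi\le0$ on $[b,\chi]$.

The diagonal matrix $F=\kappa_b(S_b-b)$ is traceless and has norm at most
$\beta$. By (\ref{E_ID1}), $\varphi'(b)\le0$ means $\overline{F^2}\le1$. Put
$T_b=JF$. From $1-T=(1+\rho J)(1+(R-\beta J)S)$ and the same identity at $b$,
\[
1-T=U(1-T_b)V_b,\qquad U=(1+\rho J)(1+\rho_bJ)^{-1}.
\]
The matrices $U^{\pm1}$ and $V_b^{\pm1}$ have norms bounded in terms of $\beta$.
As a function of $b$,
\[
-N^{-1}\log\det(UV_b)=-\overline{\log V_b}+\tfrac12\log\frac{1-\rho_b^2}{1-\rho^2}
\]
vanishes at $\chi$ and has derivative $R'(b)\varphi(b)$. So $\det(UV_b)\le1$ at
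our value of $b$. Taking $B=V_b^{-1}B_bU^{-1}$, it suffices to find a matrix
$B_b$ for $T_b$.

The matrices $J$ and $F$ are traceless and asymptotically free \cite{CS}, and
$J^2=1$. Hence for fixed $j,l\ge0$,
\begin{equation}\label{E_FREE}
N^{-1}\tr\big[(T_b^{\,j})^TT_b^{\,l}\big]=\delta_{jl}\,(\overline{F^2})^j+o(1).
\end{equation}
This holds w.h.p.\ uniformly in $F$. Indeed, the convergence of the mean is
uniform by compactness. The left side is $O(N^{-1/2})$-Lipschitz in $O$, so
deviations have probability $e^{-cN^2}$ by (F3). Finally, the possible $F$ have a
net of size $e^{O(N)}$ in operator norm.

Let $0<\lambda<1$ and $B_b=\exp\sum_{j=1}^n(\lambda T_b)^j/j$. By
(\ref{E_FREE}), $\det B_b=e^{o(N)}$. Also $(1-T_b)B_b-1=g(T_b)$ for an entire
function $g(x)=\sum g_jx^j$, so
$N^{-1}\|g(T_b)\|_{\rm HS}^2\le\sum g_j^2+o(1)$. As $n\to\infty$, $g$ tends to
$(\lambda-1)x/(1-\lambda x)$ uniformly on the unit circle. Therefore
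$\sum g_j^2\to(1-\lambda)/(1+\lambda)$. Choose $\lambda$ close to $1$ and then
$n$ large.
\end{proof}

\subsection{General Result}
Fix $0\le\chi<1$ and a number $\eta$, and put $\gamma=R_1-R(\chi)>0$. Let
$\cW_\eps$ be the set of $\theta\in\mathbb{R}^N$ for which
\[
\overline{\sech^2\theta},\quad\|\theta\|^2,\quad\la\theta,\tanh\theta\ra,\quad
\overline{h(\tanh\theta)}
\]
are within $\eps$ of $\chi$, $\gamma(1+\gamma)$, $\gamma$, $\eta$ respectively.
We call $\theta\in\cW_\eps$ an \emph{$\eps$-solution} if
$\|Ju(\theta)-\theta\|\le\eps$.

\begin{lemma}\label{L_VOL}
For all $r,\zeta>0$ there is $\eps>0$ such that w.h.p.\ every $r$-separated set
of $\eps$-solutions has at most $e^{N(\Xi+\zeta)}$ elements, where
\[
\Xi=s_0-\eta-\tfrac14\log(1-\rho^2)-2(\chi-M(\gamma))^2 .
\]
\end{lemma}

\begin{proof}
It suffices to prove this for small $\zeta$, with $O(\zeta)$ in place of
$\zeta$. Take $C$ from Lemma~\ref{L_DET}. Choose $\delta$ small in terms of
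$\zeta,C,r$, and then $\eps$ small in terms of $\delta$. Put
\[
\mathcal V=\{\theta\in\cW_\zeta:\ \|Ju(\theta)-\theta\|\le(1+3\zeta)\delta\}.
\]

\emph{Each $\eps$-solution $\theta_0$ occupies a definite volume of $\mathcal V$.}
Take $B$ for $S=\sech^2\theta_0$, and let $\theta=\theta_0+\delta Bz$ with $z$
standard Gaussian. The Jacobian at $\theta_0$ is within $O(\eps)$ of $1-T$ in
operator norm. We have $\|(1-T)Bz\|\le1+2\zeta$ w.h.p. The Taylor remainder has
norm $O(\delta^2)\,\overline{(Bz)^4}^{\,1/2}$, and
$\E\overline{(Bz)^4}\le3C^4$. So with probability at least $1/2$, we have
$\theta\in\mathcal V$ and $\|\theta-\theta_0\|\le2C\delta<r/2$.

A set of Gaussian measure $1/2$ has volume at least $(2\pi e)^{N/2}e^{-o(N)}$.
Hence $\theta_0$ accounts for a volume at least
$(2\pi e\delta^2)^{N/2}e^{-2\zeta N}$ of $\mathcal V$, and these volumes are
disjoint.

\emph{The probability that a given $\theta\in\cW_\zeta$ lies in $\mathcal V$.}
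By (\ref{E_ID2}), up to $O(\zeta)$,
\[
\|u\|^2=\kappa^2a(a+\chi)=\gamma(1+\gamma),\qquad
\la u,\theta\ra=\kappa\gamma a=\gamma^2/\rho_1 .
\]
So $\theta\in\mathcal V$ forces $\la u,Ju\ra/\|u\|^2=\omega+O(\zeta)$, where
$\omega=\gamma/(\rho_1(1+\gamma))\le\rho_1$. It also forces $Ju$ into a cap of
radius at most $(1+3\zeta)\delta$ on a sphere of squared radius
$\gamma(1+\gamma)(1-\omega^2)+O(\zeta)$. By (F1) the probability is at most
\begin{equation}\label{E_PROB}
\exp N\left[\log\delta-\tfrac12\log(\gamma(1+\gamma))
-\tfrac14\log(1-\omega^2)+O(\zeta)\right].
\end{equation}

\emph{The volume of $\cW_\zeta$.} The probability density
\[
p(x)=(2\pi\gamma)^{-1/2}\,e^{-\gamma/2-x^2/2\gamma}\cosh x
\]
is the symmetrization of $N(\gamma,\gamma)$. Since
$h(\tanh x)=\log2\cosh x-x\tanh x$, on $\cW_\zeta$ we have
\[
-\overline{\log p(\theta)}=\tfrac12\log(2\pi e\gamma)+\log2-\eta+O(\zeta).
\]
By Hoeffding's inequality for $\overline{\sech^2\theta}$, the product measure
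$p^{\otimes N}$ gives $\cW_\zeta$ a mass at most
$\exp N[-2(\chi-M(\gamma))^2+O(\zeta)]$. These two facts bound the volume of
$\cW_\zeta$.

Multiply this bound by (\ref{E_PROB}), apply Markov's inequality, and divide by
the volume per solution. The exponent obtained is
\[
\log2-\eta-\tfrac14\log\left[(1+\gamma)^2-\gamma^2/\rho_1^2\right]
-2(\chi-M(\gamma))^2+O(\zeta).
\]
By (\ref{E_ID2}) this is $\Xi+O(\zeta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_COUNT}(a)]
Let $m=\tanh\theta$ be a solution with $e(m)$ close to $-\rho_1/2$, and with
$(1-\|m\|^2,\overline{h(m)})$ close to $(\chi,\eta)$. Then $\la\theta,m\ra$ is
close to $R_1-R=\gamma$. The relation $\|\theta+Rm\|=\beta\|m\|$ shows that
$\|\theta\|^2$ is close to $kq-2R\gamma=\gamma(1+\gamma)$. By (\ref{E_TAPU}),
$\theta$ is then an $\eps$-solution for $(\chi,\eta)$. Separation of the $m$'s
implies separation of the $\theta$'s.

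Cover $[0,1-r^2]\times[0,\log2]$ by finitely many small neighborhoods and apply
Lemma~\ref{L_VOL} in each. This proves the bound with
\[
c=\min_{0\le\chi\le1-r^2}2\big(\chi-M(R_1-R(\chi))\big)^2 .
\]
If $c=0$ then $\tau$ has a positive zero, so $\beta\ge\beta_{\rm M}$.
\end{proof}

\subsection{Stability}
Let $\beta>\beta_{\rm M}$. In this subsection $\gamma=\gamma_*$, $\chi=\chi_*$,
$q=q_*$ and $\eta=h_{\gamma_*}$, so that $\Xi=\Sigma$. We call $\theta$
\emph{$\eps$-typical} if the empirical law of the $|\theta_i|$ is within
Wasserstein distance $W_2\le\eps$ of the law of $|N(\gamma,\gamma)|$.

We use Gordon's theorem \cite{GOR}. Let $\mathcal K$ be a closed subset of the
Euclidean unit sphere, with Gaussian width
$w=\E\max_{v\in\mathcal K}g\cdot v<d/\sqrt{d+1}$. Then a uniformly random
subspace of codimension $d$ meets $\mathcal K$ with probability at most
$3.5\exp[-(d/\sqrt{d+1}-w)^2/18]$.

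\begin{lemma}\label{L_HESS}
There are $c_0,r_0,\eps_0>0$ with the following property for large $N$. Let
$\theta$ be $\eps_0$-typical and $\|\theta'-\theta\|\le\eps_0$. Conditionally on
$Ju(\theta)=\theta'$, with probability at least $1-e^{-c_0N}$, we have
$\nabla^2(N\Phi)\preceq-r_0$ within distance $4r_0$ of $\tanh\theta$.
\end{lemma}

\begin{proof}
Put $m'=\chi\theta'+u(\theta)/\kappa$, which is within $\eps_0$ of
$\tanh\theta$. Let $W$ be the plane spanned by $m'$ and $\theta'$, and let $\Pi$
be the projection on $W^\perp$. The conditioning fixes $\Lambda=R-\beta J$ on
$W$:
\[
\Lambda m'=-\theta',\qquad\Lambda\theta'=2R\theta'-km' .
\]
Put $Q=\Lambda(1-\Pi)-2R'\,m'm'^T/N$, which is deterministic and has rank at most
two. For $m$ within $4r_0$ of $\tanh\theta$, and up to $O(r_0+\eps_0)$ in
operator norm,
\[
-\nabla^2(N\Phi)(m)=\mathrm{diag}\,\frac1{1-m^2}+Q+(R-\beta J)\Pi .
\]
Let $\nu>0$ be small. The set $I$ of sites with $|m_i-\tanh\theta_i|>\nu/2$ has
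at most $64r_0^2N/\nu^2$ elements. Put $S_i=1$ on $I$ and
$S_i=\sech^2\theta_i+\nu$ elsewhere. The diagonal term above is then at least
$S^{-1}$.

We first fix $I$. Below, $\approx$ denotes an error that can be made arbitrarily
small by taking first $\nu$, and then $r_0$ and $\eps_0$, small. The constants
$c_1,c_2,c_3$ depend only on $\beta$.

\emph{The directions in $W$.} The form $Q$ is non-negative on the hyperplane
$m'^\perp$. Indeed, for $x=\theta'-tm'$ orthogonal to $m'$ we have $t>0$ and
$\la x,Qx\ra=(2R+t)\|x\|^2$. Now let
\[
w=(2\gamma\chi-1)\,m'+(\gamma/k)\,\theta',\qquad n=Qw .
\]
From (\ref{E_ID1}) and (\ref{E_ID2}),
\[
\Lambda w=\theta'-\gamma m',\qquad\la m',w\ra\approx-\gamma/R',\qquad
\la\theta',w\ra\approx-\gamma\chi .
\]
Hence $n\approx\theta+\gamma\tanh\theta$ and
$\la w,Qw\ra\approx-(\gamma\chi+\gamma^2/R')$. The density $p(x)\sech^2x$ has
logarithmic derivative $-(x+\gamma\tanh x)/\gamma$. Integration by parts
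therefore gives
\[
\la n,Sn\ra\approx\gamma\chi+\gamma^2|M'(\gamma)| .
\]
By Lemma~\ref{L_TAU}, $|M'(\gamma)|<1/R'$. So
$\la n,Sn\ra\le(1-2c_1)|\la w,Qw\ra|$ for some $c_1>0$.

Since $Q$ has at most one negative direction, it is non-negative on $n^\perp$.
Split any $x$ along $w$ and $n^\perp$, and use the Cauchy--Schwarz inequality:
\[
\la x,Qx\ra\ge-\frac{\la x,n\ra^2}{|\la w,Qw\ra|}
\ge-(1-2c_1)\la x,S^{-1}x\ra .
\]
Thus $S^{-1}+Q\succeq c_1$.

\emph{Reduction to $W^\perp$.} Since $R'|M'|<1$, we can choose $b$ slightly above
$\chi$ and small $c_2,c_3>0$ such that
$\delta=R_b-R+c_2<\min(c_1/2,1/4)$ and
\[
\int\frac{\sech^2x}{1-\delta\sech^2x}\,p(x)\,dx\le b-2c_3 .
\]
Then $Y=S^{-1}+Q-\delta\succeq c_1/2$. As $Q$ has rank at most two,
$\tr Y^{-1}\le N(b-c_3)$. Let $X=(\Pi Y^{-1}\Pi)^{-1}$, acting on $W^\perp$. This
is a Schur complement of $Y$, so $Y\succeq0\oplus X$, and
\[
S^{-1}+Q+(R-\beta J)\Pi-c_2\ \succeq\ 0\oplus(X+R_b-\beta J).
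\]

\emph{The random part.} By (F2), on $W^\perp$ we have $J=2P-1$, where $P$
projects on a uniform subspace of dimension and codimension $d=N/2-1$. The matrix
$X+R_b-\beta J$ is positive if this subspace misses
\[
\mathcal K=\{v:\ v\cdot v=1,\ v\cdot(X+R_b+\beta)^{-1}v\ge1/2\beta\}.
\]
On $\mathcal K$ we have $v\cdot Av\le1$, where
$A=\frac{2\beta}{\beta-R_b}X(X+R_b+\beta)^{-1}$. By the Cauchy--Schwarz
inequality the squared width of $\mathcal K$ is at most
\[
\tr A^{-1}=d\,\frac{\beta-R_b}{\beta}+\frac{R_b}{2\beta b}\tr X^{-1}
\le d-\frac{R_b\,c_3}{2\beta b}N+O(1).
\]
By Gordon's theorem the subspace meets $\mathcal K$ with probability at most
$e^{-2c_0N}$, where $c_0>0$ depends only on $\beta$. For $r_0$ small there are at
most $e^{c_0N}$ possible sets $I$, and a union bound ends the proof.
\end{proof}

We call $\theta$ \emph{stable} if $\nabla^2(N\Phi)\preceq-r_0$ within distance
$3r_0$ of $\tanh\theta$.

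\begin{lemma}\label{L_UNST}
For all $r,\zeta>0$ there is $\eps>0$ such that w.h.p.\ every $r$-separated set
of $\eps$-typical $\eps$-solutions that are not stable has at most
$e^{N(\Sigma-c_0+\zeta)}$ elements.
\end{lemma}

\begin{proof}
Repeat the proof of Lemma~\ref{L_VOL} with $\delta$ small enough. The points
$\theta$ constructed near an unstable $\theta_0$ are $\eps_0$-typical, and the
Hessian bound fails within $4r_0$ of $\tanh\theta$. Add these two conditions to
the definition of $\mathcal V$. By Lemma~\ref{L_HESS}, the probability
(\ref{E_PROB}) gains a factor $e^{-c_0N}$.
\end{proof}

\section{Construction of the States}\label{S_ITER}

Let $\beta>\beta_{\rm M}$. Under the planted law $\PP^*$, the configuration
$\sigma$ is uniform and the law of $J$ is reweighted by $e^{-\beta H(\sigma)}$.
For any set $\mathcal B$ of configurations depending on $J$,
\[
\E\sum_{\sigma\in\mathcal B}e^{-\beta H(\sigma)}
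=\E Z\cdot\PP^*(\sigma\in\mathcal B).
\]
By Markov's inequality, for $\beta<\beta_c$,
\begin{equation}\label{E_PLANT}
\PP^*(\sigma\in\mathcal B)\le e^{-cN}\quad\Longrightarrow\quad
\mu(\mathcal B)\le e^{-cN/2}\ \text{ w.h.p.}
\end{equation}

\subsection{An Iteration}
For $t\ge0$ let $y=t\sigma+\sqrt t\,z$, with $z$ an independent standard
Gaussian vector. Start from $\gamma_0=R_1$ and $\theta^0=(R_1/\rho_1)J\sigma$. A
\emph{step at level $t$} is
\begin{equation}\label{E_STEP}
\begin{gathered}
\chi_j=M(\gamma_j+t),\qquad a_j=1-\chi_j-\chi_j\gamma_j>0,\qquad
\frac1{\gamma_{j+1}}=\frac1{R_1}+\frac{\chi_j}{\rho_1^2a_j},\\
f_j=\tanh(\theta^j+y)-\chi_j\theta^j,\qquad
\theta^{j+1}=\frac{\gamma_{j+1}}{\rho_1a_j}\,Jf_j .
\end{gathered}
\end{equation}
The scalar recursion can be rewritten as
\[
R_1-\gamma_{j+1}=\frac{\beta^2}{R_1-\gamma_j+1/\chi_j}.
\]
It is increasing in $\gamma_j$, because $|M'|\ge M^2$. Also
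$\gamma_{j+1}>\gamma_j$ exactly when $\tau(\gamma_j+t)<t$.

At level $0$, therefore, $\gamma_j$ decreases to $\gamma_*$. By
Lemma~\ref{L_TAU}, the equation $\tau(\Gamma)=t$ has a unique solution
$\Gamma(t)\ge\gamma_*$, continuous in $t$. At level $t$, started from
$\gamma_*$, the sequence $\gamma_j+t$ increases to $\Gamma(t)$. A larger starting
value gives a larger sequence. Changing variables and using (\ref{E_ID1}),
\begin{equation}\label{E_AREA}
\frac12\int_0^\infty M(\Gamma(t))\,dt
=\frac12\int_{\gamma_*}^\infty M\tau'\,d\gamma
=h_{\gamma_*}-\frac12\int_0^{\chi_*}xR'(x)\,dx=s_1 .
\end{equation}

\begin{lemma}\label{L_SE}
Make $K$ steps at level $0$ and then $L$ steps at level $t$. Under $\PP^*$, the
empirical law of $\sigma_i(\theta_i^0,\dots,\theta_i^{K+L},y_i)$ converges in
$W_2$ to a Gaussian law, and any fixed deviation has exponentially small
probability. In the limit $\theta^j$ has law $N(\gamma_j,\gamma_j)$ and is
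independent of $y$, and $\Cov(\theta^j,\theta^l)=\gamma_l$ for $j\le l\le K$.
\end{lemma}

\begin{proof}
By gauge invariance take $\sigma=(1,\dots,1)$. Write $\simeq$ when, for a
suitable coupling, any fixed error in $\|\cdot\|$ has exponentially small
probability. By (F1), $J\sigma\simeq\rho_1\sigma+\sqrt{1-\rho_1^2}\,g$ with $g$
standard Gaussian. Given $J\sigma$, (F2) also holds under $\PP^*$.

Put $v_j=f_j-a_j\sigma$ and $\xi_j=Jv_j$. We show by induction that the entries
of the $\xi_j$ are asymptotically centered Gaussians, independent of $(g,z)$,
with the same covariance matrix as those of the $v_j$.

Suppose this holds below $j$, and that $\theta^j$ has limit law
$N(\gamma_j,\gamma_j)$. Gaussian integration by parts gives
\[
\E f_j=a_j,\qquad\mathrm{Var}\,f_j=\chi_ja_j,\qquad\E\,\partial f_j/\partial\theta^j=0 .
\]
Hence $v_j$, like the earlier $v_l$, is asymptotically orthogonal to $\sigma$,
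$g$ and the $\xi_l$. Let $\mathcal U$ be the span of $\sigma$, $J\sigma$ and the
$v_l,\xi_l$ with $l<j$. The limiting Gram matrix of these vectors is
non-singular. Indeed, each $v_l$ is a non-affine function of the latest Gaussian
variable, and each $\xi_l$ has a new Gaussian component. So
$v_j\simeq\sum_{l<j}\alpha_lv_l+v^\perp$, with constant coefficients and with
$v^\perp\perp\mathcal U$. By (F1) and (F2),
\[
\xi_j\simeq\sum_{l<j}\alpha_l\xi_l+\|v^\perp\|\,g',
\]
where $g'$ is a new standard Gaussian vector. All vectors are thus $\simeq$
Lipschitz functions of independent Gaussian entries, whose empirical laws
concentrate exponentially in $W_2$. Finally,
\[
\frac{\theta^{j+1}}{\gamma_{j+1}}=\frac{J\sigma}{\rho_1}+\frac{\xi_j}{\rho_1a_j}
\]
has limiting mean $1$ and variance $1/\gamma_{j+1}$, by (\ref{E_STEP}). This
closes the induction.

The last claim says that
$\Cov(\theta^j/\gamma_j,\theta^l/\gamma_l)=1/\gamma_j$ for $j\le l$. It is clear
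for $j=0$. If it holds for $(j,l)$, then $\theta^l$ is
$(\gamma_l/\gamma_j)\theta^j$ plus independent centered noise. So
$\E[f_l\,|\,\theta^j]$ is odd in $\theta^j$, and $\E f_l\tanh\theta^j=a_l$. Also
$\E f_l\theta^j=\gamma_ja_l$. Therefore $\Cov(f_j,f_l)=\chi_ja_l$, and the last
display gives the claim for $(j+1,l+1)$.
\end{proof}

\subsection{Entropy of a State}
For a probability measure $\pi$ on configurations, let
$D_\pi(t)=\E\|\sigma-\E[\sigma|y]\|^2$, with $\sigma\sim\pi$ and $y$ as above.
This function is non-increasing. The estimator $\tanh y$ shows that
$D_\pi(t)\le M(t)\le e^{-t/2}$. The entropy of $\pi$ is \cite{GSV}
\begin{equation}\label{E_IMMSE}
\mathrm{Ent}(\pi)=\frac N2\int_0^\infty D_\pi(t)\,dt .
\end{equation}
We write $\theta(\sigma)$ for the result of $K$ steps at level $0$. It is a
Lipschitz function of $\sigma$, with a constant depending on $K$ and $\beta$.

\begin{lemma}\label{L_GOOD}
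For every $\zeta>0$ there is $r_1>0$ with the following property. For every
$\eps>0$ there are $K$, $c>0$ and a set $\cG$ depending on $J$, with
$\PP^*(\sigma\notin\cG)\le e^{-cN}$ for large $N$, such that:
\begin{itemize}
\item[(a)] for $\sigma\in\cG$, $\theta(\sigma)$ is an $\eps$-typical
$\eps$-solution, and $\la\sigma,J\sigma\ra$ and
$\|\sigma-\tanh\theta(\sigma)\|^2$ are within $\eps$ of $\rho_1$ and $\chi_*$;
\item[(b)] if $\pi$ is carried by configurations of $\cG$ whose $\theta(\sigma)$
lie within $r_1$ of a common point $\vartheta$, then
\[
\int_0^\infty\big[D_\pi(t)-M(\Gamma(t))\big]_+\,dt\le\zeta .
\]
\end{itemize}
\end{lemma}

By (\ref{E_AREA}) and (\ref{E_IMMSE}), a set of configurations as in (b) has at
most $e^{N(s_1+\zeta)}$ elements.

\begin{proof}
By Lemma~\ref{L_SE}, $\|\theta^{K+1}-\theta^K\|^2$ tends to
$(\gamma_K-\gamma_{K+1})^2+\gamma_K-\gamma_{K+1}$, which vanishes as
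$K\to\infty$. By (\ref{E_ID2}), the coefficient $\gamma_{K+1}/\rho_1a_K$ tends to
$\kappa(\chi_*)$. So $\theta^{K+1}$ is close to $Ju(\theta^K)$, and for large $K$
property (a) fails with exponentially small probability.

For (b), recall that $D_\pi$ is monotone and at most $e^{-t/2}$, and that
$M\circ\Gamma$ is continuous. It is therefore enough to show
$D_\pi(t)\le M(\Gamma(t))+4\zeta'$ at finitely many $t>0$, for some $\zeta'>0$.
These times and $\zeta'$ depend only on $\zeta$ and $\beta$.

Choose $L$ so that $L$ steps at each of these levels bring $M(\gamma_j+t)$ below
$M(\Gamma(t))+\zeta'$, from any starting value at least $\gamma_*$. This $L$ does
not depend on $K$. We require of $\sigma\in\cG$, besides (a), that at each of
these levels
\[
\E_z\|\sigma-\tanh(\theta^{K+L}+y)\|^2\le M(\Gamma(t))+3\zeta' .
\]
By Lemma~\ref{L_SE} and Markov's inequality, this fails with exponentially small
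probability.

The vector $\theta^{K+L}$ is a Lipschitz function of $\theta^K$. The constant does
not depend on $K$, since all $\gamma_j$ lie in $[\gamma_*,R_1]$. Now run the $L$
steps from $\vartheta$ instead of $\theta^K$. The result is an estimator of
$\sigma$ that depends only on $y$ and on the fixed data $J,\vartheta$. For $r_1$
small, its mean square error is larger by at most $\zeta'$.
\end{proof}

\section{Decomposition of the Gibbs Measure}\label{S_DEC}

We now prove Theorem~\ref{T_STATES}, which contains Theorem~\ref{T_COUNT}(b).
Let $\zeta$ be small compared with $c_0$. Take $r_1\le r_0$ from
Lemma~\ref{L_GOOD}. Take $\eps$ small compared with $\zeta$ and $r_1$, and small
enough for Lemmas \ref{L_VOL} and \ref{L_UNST} with $r=r_1$. Then take $K$ and
$\cG$ from Lemma~\ref{L_GOOD}. The constants in $O(\cdot)$ depend only on
$\beta$, and all statements hold w.h.p.

By (\ref{E_PLANT}), the complement of $\cG$ has exponentially small Gibbs
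weight. Since $\beta<\beta_c$,
\begin{equation}\label{E_WEIGHT}
\mu(\sigma)=e^{-N(s_0+O(\zeta))}\qquad\text{for }\sigma\in\cG .
\end{equation}

\emph{Removing the unstable points.} Take a maximal $r_1$-separated subset of
the unstable points $\theta(\sigma)$, $\sigma\in\cG$. By Lemma~\ref{L_UNST} it
has at most $e^{N(\Sigma-c_0+\zeta)}$ elements. By Lemma~\ref{L_GOOD}, the
$r_1$-ball around each accounts for at most $e^{N(s_1+\zeta)}$ configurations.
Since $\Sigma+s_1=s_0$, the total weight of these configurations is at most
$e^{-N(c_0-O(\zeta))}$. We discard them.

\emph{Exact solutions.} For a remaining $\sigma$, Eq.\ (\ref{E_TAPU}) shows that
$\nabla(N\Phi)$ has norm $O(\eps)$ at $\tanh\theta(\sigma)$. Moreover $\Phi$ is
strongly concave within distance $3r_0$ of this point. Its maximum on that ball
is therefore attained within distance $O(\eps)$ of the center. The maximum is not
on the boundary of the cube, where $h$ has infinite slope. So it is an exact
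{\sc tap} solution $m(\sigma)$, and no other solution lies within $2r_0$ of it.

By the {\sc tap} equation, $\tanh^{-1}m(\sigma)$ is within $O(\eps)$ of
$\theta(\sigma)$. Hence $m(\sigma)$ has the overlap, energy and entropy stated in
(iii).

\emph{Clusters.} Let $m^\alpha$ be the distinct values of $m(\sigma)$, and let
$\cC_\alpha$ be their preimages. For configurations in different clusters, the
points $\theta(\sigma)$ are at distance at least $r_0$. As $\theta(\sigma)$ is
Lipschitz, the clusters are at distance at least some $c>0$. By
Lemma~\ref{L_VOL} there are at most $e^{N(\Sigma+\zeta)}$ of them.

Lemma~\ref{L_GOOD}(b) applies to each cluster, with
$\vartheta=\tanh^{-1}m^\alpha$. With (\ref{E_WEIGHT}) it gives
$\mu(\cC_\alpha)\le e^{-N(\Sigma-O(\zeta))}$. Discard the clusters of weight less
than $e^{-N(\Sigma+2\zeta)}$; together they weigh at most $e^{-\zeta N}$. The
others carry almost all of the weight, so there are at least
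$e^{N(\Sigma-O(\zeta))}$ of them. This proves (i) and (ii).

\emph{Purity.} Let $\pi=\mu(\cdot\,|\,\cC_\alpha)$, with mean $\hat m$ and
covariance matrix $\hat C$. By (\ref{E_WEIGHT}) and the lower bound on
$\mu(\cC_\alpha)$, we have $\mathrm{Ent}(\pi)\ge N(s_1-O(\zeta))$. Together with
(\ref{E_AREA}), (\ref{E_IMMSE}) and Lemma~\ref{L_GOOD}(b), this gives
\[
\int_0^\infty|D_\pi-M\circ\Gamma|\,dt=O(\zeta).
\]
Put $t=\sqrt\zeta$ and average over $[t,2t]$. By monotonicity,
$D_\pi(t)\ge\chi_*-O(\sqrt\zeta)$. On the other hand, Lemma~\ref{L_GOOD}(a) gives
\[
\|\hat m-m^\alpha\|^2+D_\pi(0)=\E_\pi\|\sigma-m^\alpha\|^2\le\chi_*+O(\eps).
\]
Hence both $\|\hat m-m^\alpha\|^2$ and $D_\pi(0)-D_\pi(t)$ are $O(\sqrt\zeta)$.
The best linear estimator shows that
\[
N\,[D_\pi(0)-D_\pi(t)]\ge\tr\frac{t\hat C^2}{1+t\hat C}
\ge\|\hat C\|_{\rm op}-\frac1t .
\]
The overlap of two samples from $\pi$ has mean $\|\hat m\|^2$ and variance at
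most $3\|\hat C\|_{\rm op}/N=O(\sqrt\zeta)$. Since $\zeta$ is arbitrary, this
proves (iv) and the theorem. \hfill$\Box$

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
\em Temp. & \em Proved range & \em Value in Ref.\ \cite{PP}\\
\hline
$1/\beta_{\rm M}$ (states start to contribute) & above $0.117$ & $0.134$\\
$1/\beta_c$ (static transition) & $0.0645$ to $0.0667$ & $0.065$\\
\hline
\end{tabular}
\caption{The ends of the interval covered by Theorems 1(b) and 2.}
\end{table}

Between the two temperatures of Table 1, the paramagnetic entropy $s_0$ is thus
the sum of the entropy $s_1$ of one pure state and the entropy $\Sigma$ of the
choice of the state.

Some parts of the picture of Ref.\ \cite{PP} are not proved here. We have not
computed the typical number of solutions away from the equilibrium energy and
entropy. We have not shown that $\Sigma$ vanishes exactly at $\beta_c$; our bounds
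give only $0\le\Sigma(\beta_c)\le s_0(15)<0.008$. Above $T_{\rm M}$,
Theorem~\ref{T_COUNT}(a) concerns {\sc tap} solutions and does not exclude other
kinds of clustering. Finally, the proofs use the randomness of $J$ and do not
apply to the sine or fully-frustrated models.

\appendix
\section*{Appendix}

\subsection*{Proof of Lemma~\ref{L_TAU}}
We have $M(\gamma)=e^{-\gamma/2}\,\E\sech(\sqrt\gamma z)$ with $z$ standard
Gaussian. Since $\sech$ is a characteristic function, $M$ is a mixture of
exponentials $e^{-\lambda\gamma}$ with $\lambda\ge1/2$. So $|M'|/M$ is decreasing
and at least $1/2$. From $\sech x\ge e^{-x^2/2}$ and $\int\sech=\pi$,
\begin{equation}\label{E_MB}
\frac{e^{-\gamma/2}}{\sqrt{1+\gamma}}\le M(\gamma)
\le e^{-\gamma/2}\sqrt{\frac{\pi}{2\gamma}} .
\end{equation}
Write $\chi=M(\gamma)$ and $v=\chi R(\chi)$, which increases with $\chi$. Then
\[
\tau'=1-\chi R'\,\frac{|M'|}{M},\qquad
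\chi R'=\frac{v}{\chi(1+2v)}=\frac{\beta}{1+2v}\sqrt{\frac{v}{1+v}} .
\]
The last expression increases with $v$ for $v<v_0=(\sqrt5-1)/4$. So $\tau'$ is
strictly increasing on the half-line of $\gamma$ where $v<v_0$.

We claim that $v<v_0$ at any zero $\gamma>0$ of $\tau$ with $\tau'(\gamma)\ge0$.
Put $j=\gamma\chi$. Eq.\ (\ref{E_ID2}) reads $v(1-\chi-2j)=j(j+\chi)$, so
$(1+2\gamma)\chi<1$. The function
$\log(1+2\gamma)-\frac12\log(1+\gamma)-\gamma/2$ is concave, vanishes at $0$ and
is positive at $2$. By (\ref{E_MB}) we conclude that $\gamma>2$, $\chi<1/5$ and
$j<1/2$.

The condition $\tau'\ge0$ implies $\chi R'\le2$, that is,
\begin{equation}\label{E_PSI}
j(5+\gamma-4\chi-4j)+2\chi\le2 .
\end{equation}
In the region just found, the left side increases in each of $\gamma,\chi,j$.
Suppose that $v\ge v_0$. Then $\chi\ge v/(2+4v)>0.095$. Using this bound for
$\gamma\ge3$ and (\ref{E_MB}) otherwise, we get the lower bounds
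\[
\begin{array}{c|ccc}
\text{range of }\gamma&\chi&j&\text{left side of (\ref{E_PSI})}\\ \hline
[2,2.5]&0.15&0.38&2.15\\ {}
[2.5,3]&0.11&0.33&2.11\\ {}
[3,\infty)&0.095&0.285&2.03
\end{array}
\]
Each line contradicts (\ref{E_PSI}), which proves the claim.

For $\beta>\beta_{\rm M}$, $\tau$ is negative at some point. Let $\gamma$ be the
first zero to the right of that point. Then $\tau'(\gamma)\ge0$, so by the claim
$\tau'$ is strictly increasing on a neighborhood of $[\gamma,\infty)$. Since
$\tau<0$ just to the left of $\gamma$, we must have $\tau'(\gamma)>0$. Hence
$\gamma=\gamma_*$, and the lemma follows. \hfill$\Box$

\subsection*{Proof of Theorem~\ref{T_WINDOW}}
At $\beta=8.5$, Eq.\ (\ref{E_MB}) gives $M(5)<0.0461$. Then $R(M(5))<2.94$ and
$R_1>8.01$, so $\tau(5)<0$ and $\beta_{\rm M}<8.5$.

We have $s_0=\frac14\log(16\rho_1/\beta)$, which decreases with $\beta$ and is
negative at $15.5$. When $s_0<0$, w.h.p.\ no configuration has energy close to
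$-\rho_1/2$, and $Z$ is exponentially smaller than $\E Z$. So $\beta_c<15.5$.

For $\beta\le15$ we use the second moment method, as in Ref.\ \cite{BS}. Let $X$
count the configurations with $|\la\sigma,J\sigma\ra-\rho_1|\le\delta$. Then
$\E X=e^{N(s_0+O(\delta))}$. The compression $C$ of $J$ to a fixed plane has
density proportional to $\det(1-C^2)^{(N-6)/4}$ \cite{MUI}, and
$\det(1-C^2)\le(1-C_{11}^2)(1-C_{22}^2)$. Apply this in the orthogonal basis
$\sigma\pm\sigma'$. By Chernoff's bound, for every $b\ge0$, the pairs with
overlap $\pm x$ contribute to $\E X^2$ an exponent at most
\begin{equation}\label{E_PAIR}
\log2+h(x)+G(b(1+x))+G(b(1-x))-b\rho_1+O(\delta).
\end{equation}
We show that their exponent is at most $2s_0+O(\delta)$ in all cases.

For $x\le0.94$ take $b=\beta$. Since $G''(y)\le1/4y^2$, the exponent is at most
$2s_0-d(x)+O(\delta)$, where $d(x)=\log2-h(x)+\frac14\log(1-x^2)$. We have
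$d(0)=d'(0)=0$, $d''$ has the sign of $1-3x^2$, and $d(0.94)>0.02$. So $d\ge0$ on
this range.

For $x\ge0.94$ put $p=(1-x)/2\le0.03$. If $\beta\le8$, then $h(x)<0.135<s_0$, and
the trivial bound $s_0+h(x)$ suffices. If $8\le\beta\le15$, take
$b=\beta/(1+x)$. Put $p'=p/(1-p)\le0.031$, and use $G(y)\le y^2/4$ and
$\beta\rho_1\ge\beta-\frac12$. Then (\ref{E_PAIR}) is at most
\[
s_0+h(x)-\lambda p'+O(\delta)\le s_0+e^{-\lambda}+O(\delta),\qquad
\lambda=\frac\beta2-\frac14-0.00775\,\beta^2 .
\]
Here $\lambda$ increases with $\beta$. On $[8,13]$ we have
$e^{-\lambda}<0.039<0.042<s_0$. On $[13,15]$ we have
$e^{-\lambda}<0.0072<0.0077<s_0$.

By the Paley--Zygmund inequality, $Z\ge e^{-O(\delta)N}\E Z$ with probability at
least $e^{-O(\delta)N}$. As $\log Z$ is $\beta N$-Lipschitz in $O$, (F3) now gives
$N^{-1}\log Z\to\log2+G(\beta)$. So $\beta_c\ge15$.

Finally, (\ref{E_ID1}), (\ref{E_SIGMA}) and an integration by parts give
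\[
2\Sigma=\int_0^{\gamma_*}M\,d\gamma-\chi_*\gamma_*
-\int_{\chi_*}^1\big(R_1-R(x)\big)\,dx .
\]
This expression is stationary in $\gamma_*$ and $\chi_*$, which are smooth in
$\beta$ by Lemma~\ref{L_TAU}. Since $R_1-R(x)$ is strictly increasing in $\beta$,
$\Sigma$ is strictly decreasing. By Theorem~\ref{T_STATES}(ii), $\Sigma\ge0$ on
$(\beta_{\rm M},\beta_c)$, and so $\Sigma>0$ there. \hfill$\Box$

\end{document}
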